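\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\bra}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fJ}{\mathfrak J}
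\newcommand{\tF}{\widetilde F}
\newcommand{\bD}{\mathbf D}
\newcommand{\DD}{\mathbb D}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Modified scattering for large solutions]{The modified scattering for large solutions of Yang--Mills--Dirac and Maxwell--Dirac equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the massive Dirac equation on $\R^{1+3}$ coupled to a gauge field with any compact structure group. We prove global existence to the future, the sharp $t^{-3/2}$ decay of the spinor, and modified scattering in two regimes of large data, with no assumption of symmetry or compact support. In the first, the gauge field is arbitrarily large and need only decay like $|x|^{-2}$, while the spinor has small charge. In the second, the charge is arbitrarily large too, and the data are given on a sufficiently late Cauchy surface of an explicit foliation. A Wilson line takes the place of the logarithmic phase correction. The main step is a pointwise bound for large Yang--Mills fields which loses only $t^{o(1)}$ against scaling.
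\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a compact Lie group acting unitarily on a finite dimensional space $\mathcal V$, and fix an invariant inner product on its Lie algebra $\fg$. We study the Yang--Mills--Dirac equations on $\R^{1+3}$, with metric $\eta=-dt^2+dx^2$:
\begin{equation}\label{ymd}\tag{YMD}
\left\{\begin{aligned}
&D_t\psi+\al^jD_j\psi+im\beta\psi=0,\\
&D_\mu F^{\mu0}=\cJ(\psi,\psi),\qquad D_\mu F^{\mu j}=\cJ(\psi,\al^j\psi).
\end{aligned}\right.
\end{equation}
The unknowns are a spinor $\psi$ with values in $\mathbb C^4\otimes\mathcal V$ and a $\fg$-valued $1$-form $A$. We write $D_\mu=\partial_\mu+A_\mu$ and $F_{\mu\nu}=[D_\mu,D_\nu]$. The Dirac matrices $\al^j,\beta$ are anticommuting Hermitian involutions, and $m>0$. The symmetric $\fg$-valued form $\cJ$ is defined by
\[
\bra{\cJ(\phi,\psi),X}=c_0\operatorname{Re}\bra{\phi,iX\psi},\qquad X\in\fg,
\]
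where $c_0\in\R$ is a coupling constant. The choice $G=U(1)$ gives the full Maxwell--Dirac system, and $G=SU(3)$ gives classical chromodynamics. The charge $Q=\|\psi(t)\|_{L^2}^2$ is conserved. So is the energy, but it has no sign.

The long-time theory is best developed for $G=U(1)$ and small data. Global solutions were constructed by Georgiev \cite{geo}, Flato, Simon and Taflin \cite{fst}, who also proved asymptotic completeness, and Psarelli \cite{psa}. For the model with zero magnetic field, Cho, Kwon, Lee and Yang \cite{ckly} proved $t^{-3/2}$ decay and scattering after a logarithmic phase correction, following the work of Pusateri \cite{pusa} on the boson star equation. Herr, Ifrim and Spitz \cite{his} and Cho and Lee \cite{cl} obtained such asymptotics for the full system in the Lorenz gauge. See \cite{cl2} for the failure of linear scattering, and \cite{bor} for a related Dirac--wave system. For the massive Maxwell--Klein--Gordon equations, Fang, Wang and Yang \cite{fwy} allowed a large Maxwell field with a small scalar field. There the large part of the solution satisfies a linear equation.

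For non-abelian groups, Eardley and Moncrief \cite{em} proved global regularity of large Yang--Mills--Higgs fields. Choquet-Bruhat and Christodoulou \cite{cbc} treated small solutions with massless spinors by conformal compactification, a method which also gives decay of large, rapidly decaying Yang--Mills--Higgs fields \cite{tau}. Wei, Yang and Yu \cite{wyy} proved decay for large data whose energy is finite with the weight $|x|^{1+\epsilon}$. This excludes the tail $|x|^{-2}$ of a charged non-abelian field.

Our aim is a modified scattering theory for \eqref{ymd} in which the gauge field, and the charge as well, may be large. To state the result we introduce coordinates $(s,y)\in\R\times\R^3$ by
\begin{equation}\label{coord}
t=\bra y\sinh s,\qquad x=y\cosh s .
\end{equation}
The level sets $\Sigma_s$ of $s$ are Cauchy surfaces. They start from $\Sigma_0=\{t=0\}$, and for bounded $y$ they approach the hyperboloids $t^2-|x|^2=e^{2s}/4$. We have
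\[
\eta=\tau^2g,\qquad g=-ds^2+h_s,\qquad \tau^2=\bra{t-|x|}\bra{t+|x|},
\]
where $h_s$ is a Riemannian metric. We rescale the spinor by
\[
\psi=\tau^{-\frac32}\Lambda\Psi,\qquad \Lambda=\exp\Big(\frac{\gamma}2\,\frac{\al\cdot y}{|y|}\Big),\qquad \tanh\gamma=\frac{|y|}{\bra y}\tanh s .
\]
Here $\Lambda$ represents the boost which takes $\partial_t$ to the unit normal of $\Sigma_s$. Measuring tensors, volumes and gauge covariant derivatives on $\Sigma_s$ with $ds^2+h_s$, we set
\[
\|F\|_{\cH^n}=\sup_{d\ge1}\sum_{j\le n}\|D^jF\|_{L^2(d\le\bra y\le 2d)},\qquad
\|\Psi\|_{\cX^n}=\sum_{a+b\le n}\|\bra y^aD^b\Psi\|_{L^2}.
\]
The charge is $Q=\|\Psi\|_{L^2(\Sigma_s)}^2$. At $t=0$ these norms read, in Euclidean terms,
\begin{equation}\label{flat}
\|F\|_{\cH^n}\sim\sup_{d\ge1}\sum_{j\le n}d^{\frac12+j}\|D^jF\|_{L^2(d\le\bra x\le2d)},\quad
\|\Psi\|_{\cX^n}\sim\sum_{j\le n}\|\bra x^nD^j\psi\|_{L^2}.
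\end{equation}

\begin{thm}\label{mainthm}
For every $K\ge1$ there is $\ve>0$ with the following property. Let $s_0\ge0$, and let smooth data for \eqref{ymd} on $\Sigma_{s_0}$ satisfy the Gauss constraint and
\begin{equation}\label{data}
\|F\|_{\cH^7}+\|\Psi\|_{\cX^7}\le K,\qquad Q\le\ve e^{s_0}.
\end{equation}

$(i)$ There is a smooth solution on $\{s\ge s_0\}$, unique up to gauge. For every $\delta>0$ its Cartesian components obey
\begin{align}
|\psi(t,x)|&\les\bra{t+|x|}^{-\frac32},\label{dec1}\\
|F(t,x)|&\les_\delta\bra t^{\delta}\bra{t+|x|}^{-\frac12}\bra{t-|x|}^{-\frac32},\label{dec2}\\
\|F(t,|x|\,\cdot)\|_{L^2(\Sp)}&\les_\delta\bra t^{\delta}\bra{t+|x|}^{-1}\bra{t-|x|}^{-1},\label{dec3}
\end{align}
with constants that depend on $K$ but not on $s_0$.

$(ii)$ Let $\cW(s,y)\in G$ be the Wilson line along the curves $y=\mathrm{const}$:
\[
\partial_s\cW=-A(\partial_s)\cW,\qquad \cW(s_0,y)=1 .
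\]
There is $\phi\in L^2(\R^3)$ with $\|\phi\|_{L^2}^2=Q$ such that
\begin{equation}\label{scatt}
\lim_{t\to\infty}\|\cW^{-1}\psi(t)-U(t)\phi\|_{L^2(\R^3)}=0 .
\end{equation}
Here $U(t)$ is the free Dirac group, and $\cW^{-1}\psi$ is extended by zero to $\{s<s_0\}$.
\end{thm}

\begin{rem}[Large fields]
Take $s_0=0$. By \eqref{flat}, the theorem admits any field with $D^jF=O(\bra x^{-2-j})$ for $j\le7$, whatever its size and its behavior at infinity. Only $\|\psi(0)\|_{L^2}$ has to be small. The solution is global in both directions, since $t\mapsto-t$ only changes the signs of $\al^j,\beta,c_0$. The case $\psi=0$ gives decay of large charged Yang--Mills fields without symmetry.
\end{rem}

\begin{rem}[Large charges]
If $e^{s_0}\ge K^2/\ve$, the second condition in \eqref{data} follows from the first. For example, take any $\Psi\in C_0^\infty(\R^3_y)$, let $A$ vanish on $\Sigma_{s_0}$, and solve the Gauss constraint by integrating along rays from $y=0$. Then $K$ is bounded independently of $s_0$, so the theorem applies for all large $s_0$. These solutions describe expanding clouds of arbitrary shape and charge. We know of no earlier theorem of this kind, even for the Maxwell--Dirac system.
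\end{rem}

\begin{rem}
For the small abelian solutions of \cite{his}, the potential is asymptotically homogeneous of degree $-1$ inside the light cone, so $\cW$ is the familiar logarithmic phase. Some restriction like \eqref{data} is needed for decay, and $\ve$ must depend on $K$, because the Maxwell--Dirac system has solitary waves \cite{egs} of arbitrarily small charge \cite{cs}. We do not settle global regularity for all large data, and we do not know whether the factor $\bra t^\delta$ can be removed.
\end{rem}

In the metric $g$ the mass becomes $\mu=m\tau\gtrsim e^s$. The spinor therefore freezes and acts as a static source, which prevents the field from becoming small. The errors in this picture are of size $e^{-s}$ times high norms of the solution. For small data those norms grow like $e^{C\ve s}$, which is harmless. For large data even a bound $e^{C(K)s}$ is useless. We show that they grow at most like $\exp(C(K)(s-s_0)^{3/4})$.

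The proof is a gauge invariant bootstrap argument. We estimate $F$ through the light cone representation of Eardley and Moncrief \cite{em}, in the form given by Klainerman and Rodnianski \cite{kr} and used in \cite{wyy}. The new point is that every term is either sublinear in $\|F\|_{L^\infty}$, or linear with a long time delay. The higher energy estimates are then triangular, thanks to a first order operator adapted to \eqref{coord}. The spinor is bounded pointwise by an ordinary differential equation along timelike curves, an idea of Klainerman \cite{kl}. Our two normal forms come from the Foldy--Wouthuysen transformation \cite{fw} and Gordon's decomposition of the current. The foliation \eqref{coord} is a Lorentzian version of spheroidal coordinates. It plays the role of the Euclidean-hyperboloidal foliation of LeFloch and Ma \cite{lm}.

Section \ref{sec-decay} contains the conformal system and the pointwise bounds for the spinor. Section \ref{sec-null} collects the estimates on backward light cones. In Section \ref{sec-main} we reduce part $(i)$ to an $L^\infty$ estimate and a weighted energy estimate, which are proved in Section \ref{sec-energy}. Part $(ii)$ is proved in Section \ref{sec-asym}.

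\subsection{Notations}
\noindent$\bullet$ Constants may depend on $K,m,c_0,G,\mathcal V$, but never on $s_0$ or on the length of a time interval. We write $\bra y=(1+|y|^2)^{1/2}$ and $N=\partial_s$.

\noindent$\bullet$ Let $e_0=N$, and let $e_j$ be $\tau$ times the image of $\partial_j$ under the boost above. This frame is $g$-orthonormal and parallel along $N$. From now on components and pointwise norms refer to it.

\noindent$\bullet$ $D$ combines $A$ with the Levi-Civita and spin connections of $h_s$, and $D_s=\partial_s+A(N)$ on components. The matrices $\al,\beta$ are parallel for both. We write $\nabla$ for the flat connection of $\eta$, $\bD=\nabla+A$, and $\square=\eta^{\mu\nu}\bD_\mu\bD_\nu$.

\noindent$\bullet$ A tensor which does not depend on the solution is \emph{regular} if it is uniformly bounded together with each of its covariant derivatives. The letter $c$ denotes any regular coefficient, possibly matrix valued.

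\section{Function spaces and Time decay}\label{sec-decay}

\subsection{The conformal system}
Write $y=\theta\sinh\chi$ with $\theta\in\Sp$. Then $t\pm|x|=\sinh(s\pm\chi)$, and hence
\[
\tau^2=\cosh^2s+|y|^2=\sinh^2s+\bra y^2,\qquad h_s=d\chi^2+R^2d\theta^2,\qquad R=\frac{|y|\cosh s}{\tau}.
\]
The second fundamental form $k=\frac12\partial_sh_s$ is $\kappa=\tau^{-2}|y|^2\tanh s$ times the projection onto the angular directions. Thus, for $s\ge0$,
\begin{equation}\label{sign}
0\le k\le\kappa\le1,\qquad\operatorname{tr}k=2\kappa ,
\end{equation}
and
\begin{equation}\label{vol}
\bra y^{-3}dy\le d\mathrm{vol}_{h_s}=\frac{\cosh^2s}{\tau^2}\,\frac{dy}{\bra y}\le\frac{dy}{\bra y}.
\end{equation}

For $\chi\le2$, the metric $h_s$ is a smooth function of $(y,\tanh s)$ on a compact set. For $\chi\ge1$ we have $R\gtrsim1$, and all derivatives in $(s,\chi)$ of $\log R$, $\log\tau$ and $\log\bra y$ are bounded. So the $h_s$ have uniformly bounded geometry, and $k$, $d\log\tau$, $d\log\bra y$ are regular. In particular $\bD$ and $(D_s,D)$ differ on tensors by a regular term. By Kato's inequality, the covariant Sobolev embeddings $H^1\subset L^6$ and $H^2\subset L^\infty$ hold on unit balls, uniformly in $s$ and $A$.

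Put $E_j=F_{0j}$, $B_j=\frac12\epsilon_{jln}F_{ln}$, $\cD=\al^jD_j$ and $\mu=m\tau$. By the conformal covariance of the Dirac and Yang--Mills operators, \eqref{ymd} is equivalent to
\begin{gather}
\cL\Psi:=(D_s+\kappa+\cD+i\mu\beta)\Psi=0,\label{dirac}\\
(D_s+2\kappa-k)E+\curl B=-J,\qquad (D_s+2\kappa-k)B-\curl E=0,\label{max}\\
\dv E=\cJ(\Psi,\Psi),\qquad\dv B=0,\label{gauss}
\end{gather}
where $J^j=\cJ(\Psi,\al^j\Psi)$. The commutators are
\begin{equation}\label{comm}
[D_s,D_j]=-k_{jl}D_l+E_j+c,\qquad[D_j,D_l]=F_{jl}+c .
\end{equation}

\begin{lemma}[Energy inequality]\label{lem-energy}
Let $\mathsf A^jD_j$ be either $\cD$ or the operator $(E,B)\mapsto(\curl B,-\curl E)$, acting on tensor-valued fields. Suppose that
$(D_s+\kappa+\mathsf A^jD_j+\sM)u=f$ with $\sM+\sM^*\ge0$. Then
\begin{align*}
\|u(s)\|_{L^2}&\le\|u(s_0)\|_{L^2}+\int_{s_0}^s\|f\|_{L^2},\\
\|u(s)\|_{\cH^0}&\les\bra{s-s_0}^{\frac12}\Big(\|u(s_0)\|_{\cH^0}+\int_{s_0}^s\|f\|_{\cH^0}\Big).
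\end{align*}
\end{lemma}
\begin{proof}
We have $(\partial_s+\operatorname{tr}k)|u|^2+\dv\bra{u,\mathsf Au}\le2|u||f|$ and $|\bra{u,\mathsf Au}|\le|u|^2$. Integrate over the causal past of a large ball, or of a shell $\{d\le\bra y\le2d\}$. The latter meets $O(\bra{s-s_0})$ dyadic shells, since $|D\chi|=1$.
\end{proof}

By \eqref{sign} the lemma applies to \eqref{max}, with $\sM=\kappa-k$. Each commutation with $D$ adds a copy of $k\ge0$ to $\sM$. So it also applies to $D^nF$, with the source
\begin{equation}\label{comm-F}
cD^nJ+\sum_{a<n}cD^aF+\sum_{a+b<n}c\,[D^aF,D^bF].
\end{equation}

\subsection{Time decay of the spinor}
Consider a smooth solution on $[s_0,s_1]$ with data as in \eqref{data} and with finite $\cH^7$ and $\cX^7$ norms. We set
\[
T=2+s_1-s_0,\qquad M(s)=1+\sup_{s_0\le s'\le s}\|F(s')\|_{L^\infty},
\]
and $M(s)=0$ for $s<s_0$. Our a priori assumption, in force through Section \ref{sec-null}, is that on $[s_0,s_1]$
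\begin{equation}\label{apriori}
\fe(s):=e^{-s}\|\Psi\|_{\cX^6}\big(1+\|\Psi\|_{\cX^6}+\|F\|_{\cH^6}\big)^2\le e^{-\frac12(s-s_0)} .
\end{equation}
Since $\mu\gtrsim e^s$, the Sobolev embedding gives
\begin{equation}\label{sob}
\mu^{-1}\bra y^a|D^b\Psi|\,\big(1+|D^{\le2}\Psi|+|D^{\le2}F|\big)^2\les\fe(s),\qquad a+b\le4 .
\end{equation}

\begin{prop}\label{prop-point}
On $[s_0,s_1]$ we have
\[
|\Psi|\les\bra y^{-2},\qquad|D\Psi|\les\bra y^{-1}\Big(T+\int_{s_0}^{s_1}|E(s',y)|\,ds'\Big).
\]
\end{prop}
\begin{proof}
Let $\Phi=\Psi-\frac i{2\mu}\beta\cD\Psi$. The matrix $\beta$ anticommutes with $\cD$, and $D\mu=c\bra y$. So \eqref{dirac} and \eqref{comm} give
\[
(D_s+\kappa+i\mu\beta)\cD\Psi=2i\mu\beta\cD\Psi+cD^2\Psi+cD\Psi+c\bra y\Psi+cF\Psi .
\]
After multiplication by $-\frac i{2\mu}\beta$, the first term on the right becomes $\cD\Psi$. It cancels $(D_s+\kappa+i\mu\beta)\Psi=-\cD\Psi$. Therefore
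\begin{equation}\label{ode}
(D_s+\kappa+i\mu\beta)\Phi=\cR:=\mu^{-1}\big(cD^2\Psi+cD\Psi+c\bra y\Psi+cF\Psi\big).
\end{equation}
By \eqref{sob},
\begin{equation}\label{rem}
\bra y^2\big(|\cR|+|\Phi-\Psi|\big)+\bra y\big(|D\cR|+|D\Phi-D\Psi|\big)\les\fe(s).
\end{equation}
Now $\partial_s|\Phi|\le|\cR|$, and integration in $s$ proves the first bound. Differentiating \eqref{ode}, we obtain
\[
(D_s+\kappa+k+i\mu\beta)D\Phi=D\cR+E\Phi+c\bra y\Phi .
\]
Hence $\bra y\partial_s|D\Phi|\les1+|E|$, which proves the second.
\end{proof}

\subsection{Nonlinear term estimates}
The current $J$ oscillates rapidly but does not decay. We remove it by setting
\[
P^j=\frac1{2\mu}\cJ(\Psi,i\beta\al^j\Psi),\qquad\tF=(E-P,B),\qquad\fJ=(d_A\tF,\,d_A{*\tF}).
\]
Here $\tF$ is viewed as a $2$-form and $d_A$ is the covariant exterior derivative. We also define the majorant
\[
\Gamma(y)=\bra y^{-3}\Big(T+\int_{s_0}^{s_1}|E(s',y)|\,ds'\Big).
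\]

\begin{lemma}\label{lem-source}
The field $\tF$ solves \eqref{max} with right hand sides $O(\bra y^{-3}\fe(s))$. Moreover
\[
(1+|F|)|P|+|DP|\les\bra y^{-3},\qquad|DJ|+|\fJ|+|\bD\fJ|\les\Gamma .
\]
\end{lemma}
\begin{proof}
Call \emph{remainder} any sum of terms $\mu^{-1}c\,\cJ(\Psi,c\Psi)$ and $\mu^{-1}c\,\cJ(\Psi,cD\Psi)$. Both $P$ and $DP$ are remainders. Since $(i\beta\al^j)(-i\beta)=-\al^j$, equation \eqref{dirac} shows that $D_sP+J$ is one too. So the right hand sides for $\tF$ are remainders, and each component of $\fJ$ is a remainder up to a multiple of $\cJ(\Psi,\Psi)$. By \eqref{sob} a remainder is $O(\bra y^{-3}\fe)$, even after multiplication by $1+|F|$.

Next, \eqref{dirac} and \eqref{comm} give
\[
|D_s\Psi|\les\mu|\Psi|+|D\Psi|,\qquad|D_sD\Psi|\les\mu(|\Psi|+|D\Psi|)+|D^2\Psi|+|F||\Psi| .
\]
The mass term does not contribute to $D_s\cJ(\Psi,\Psi)$. Thus $|DJ|$, $|\fJ|$ and $|\bD\fJ|$ are bounded by a multiple of
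\[
|\Psi|(|\Psi|+|D\Psi|)+\mu^{-1}\big(|D\Psi|^2+|\Psi||D^2\Psi|+|F||\Psi|^2\big).
\]
This is $O(\Gamma)$ by Proposition \ref{prop-point} and \eqref{sob}.
\end{proof}

\begin{cor}\label{cor-low}
For $s\in[s_0,s_1]$,
\[
\|F(s)\|_{\cH^0}\les T^{\frac12},\qquad\|\Gamma\|_{L^2(dy/\bra y)}\les T^{\frac32},\qquad\|F(s)\|_{\cH^1}\le T^CM(s).
\]
\end{cor}
\begin{proof}
Note that $\bra y^{-3}\in L^2(dy/\bra y)$. The first bound is Lemma \ref{lem-energy} for $\tF$. The second follows from it, because \eqref{vol} gives
$\|\bra y^{-3}E\|_{L^2(dy/\bra y)}\le\|\bra y^{-2}E\|_{L^2(\Sigma_s)}\les\|E\|_{\cH^0}$.
For the third, apply Lemma \ref{lem-energy} to $DF$, whose source \eqref{comm-F} is $O(\Gamma+M|F|)$.
\end{proof}

\section{Null-structure}\label{sec-null}
Fix a point $p\in\Sigma_{s_p}$ with $s_0<s_p\le s_1$, and let $\tau_p=\tau(p)$. Let $\hat x^\mu$ be inertial coordinates centered at $p$, with axes along $e_\mu(p)$. The part of the backward light cone of $p$ in $\{s\ge s_0\}$ is
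\[
\cC=\{\hat x=\ell\,(-1,\omega):\ \ell\ge0,\ \omega\in\Sp,\ s\ge s_0\}.
\]
On $\cC$ we use the coordinates $(r,\omega)$, where $r=s_p-s\in[0,r_*]$ and $r_*=s_p-s_0$. The sphere $S_r=\cC\cap\Sigma_{s_p-r}$ has $g$-metric $\Omega^2d\omega^2$ and area element $dS=\Omega^2d\omega$, where $\Omega=\ell/\tau$. If $\nu$ is its outer unit normal in $\Sigma_s$, then $L:=\partial_r=\nu-N$. Let $b=\eta(N,\partial_\ell)$. Since $\eta(L,N)=\tau^2$, we have $\partial_r\ell=\tau^2/b$. We set
\[
\lambda=\partial_r\log\ell=\frac{\tau^2}{\ell b},\qquad\vartheta=\frac{\tau_p^2}{\tau b}.
\]

\begin{lemma}[Geometry of the cone]\label{lem-cone}
The following hold uniformly in $p$.

$(i)$ $\lambda\vartheta\le\Omega^{-1}$ and $|\partial_r\log(\lambda\Omega^2)|\le1+\lambda$.

$(ii)$ For $r\le2$ we have $\Omega\sim r$, $\lambda\sim r^{-1}$ and $\vartheta\sim1$.

$(iii)$ For $r\ge1$ we have $\lambda\les1$ and $1\les\Omega\les e^{Cr}$. In a ball of fixed small radius about each such point, $\cC$ is a graph with uniformly bounded derivatives. On this part of $\cC$, the fields $L$, $d\log\lambda$, $d\log\vartheta$, $d\log\Omega$ are regular, and so is $\Omega\,\omega^*\zeta$ for any fixed smooth $1$-form $\zeta$ on $\Sp$.
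\end{lemma}
\begin{proof}
The Lie derivative of $\eta$ along $N$ is $2(N\log\tau)\eta+2\tau^2k$, and the generators are null lines. Hence $\partial_rb=k(\nu,\nu)b$. By \eqref{sign}, $0\le\partial_r\log b\le1$, so $b\ge b|_{r=0}=\tau_p$. Now $(i)$ follows from $\lambda\vartheta=(\tau_p/b)^2\Omega^{-1}$ and $\lambda\Omega^2=\ell/b$. For $r\le2$ we have $\tau\sim b\sim\tau_p$ and $\ell\sim\tau_pr$, which gives $(ii)$.

Let $r\ge1$ and $q\in S_r$. We claim that at $q$
\begin{equation}\label{three}
\tau_p\les\ell,\qquad\tau^2\les\tau_p\ell,\qquad|\eta(N_p,N_q)|\les\ell b .
\end{equation}
The first bound holds because $\ell$ increases with $r$. For the second, let $u=t-|x|$ and $v=t+|x|$. The position vector is $u\partial_u+v\partial_v$, while $N=\bra u\partial_u+\bra v\partial_v$. So $N_p\pm p$ are future causal, and $|\eta(p,q-p)|\le\eta(N_p,q-p)=\tau_p\ell$. Also $|\eta(p,p)|\le\tau_p^2$ and $\bra{v(q)}\le\bra{v(p)}\le\tau_p^2$. It follows that
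\[
\tau^2\les|\eta(q,q)|+\bra{v(q)}=|\eta(p,p)+2\eta(p,q-p)|+\bra{v(q)}\les\tau_p\ell .
\]
For the third, let $(s,y)$ and $(s',y')$ be the coordinates of $p$ and $q$. Put $a=\bra y\bra{y'}$ and $d=y\cdot y'$, so that $a\ge1+|d|$. From \eqref{coord},
\begin{align*}
|\eta(N_p,N_q)|&=a\cosh s\cosh s'-d\sinh s\sinh s',\\
\ell b=\eta(N_q,q-p)&=a\sinh s\cosh s'-d\cosh s\sinh s'-\sinh s'\cosh s' .
\end{align*}
If $d\ge0$, the first line equals $(a-d)\cosh s\cosh s'+d\cosh r$, and the second is at least $(a-d)(\sinh s-\sinh s')\cosh s'+d\sinh r$. If $d<0$, the first is at most $2a\cosh s\cosh s'$, and the second is at least $a(\sinh s-\sinh s')\cosh s'$. As $r\ge1$, we have $\sinh s-\sinh s'\gtrsim\cosh s$. This proves \eqref{three}.

From \eqref{three} we get $\lambda\les1$ and $\Omega\gtrsim1$. Then $|\partial_r\log\Omega|\les1$ gives $\Omega\les e^{Cr}$.

Write points near $q$ as $q+z'+z_\perp N_q$, with $z'\in T_q\cC$. The frame $e_\mu$ is uniformly smooth in these affine coordinates, since $\nabla$ differs from $(D_s,D)$ by a regular term. As $q-p=L/\lambda$, the equation of the cone is $z_\perp=-\frac\lambda2g_q(z,z)$, where $z=z'+z_\perp N_q$. By the implicit function theorem, $\cC$ is given in a ball of fixed radius by $z_\perp=\lambda H(z')$, where $H$ has uniformly bounded derivatives. Consequently, for an affine function $f$ on $\R^{1+3}$, every derivative of $f|_\cC$ of positive order is bounded at $q$ by a multiple of
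\begin{equation}\label{affine}
|Lf|+|d_Sf|+\lambda|Nf|,
\end{equation}
where $d_S$ is the differential along $S_r$. We shall use
\begin{equation}\label{inverse}
g^{-1}=L\otimes L+L\otimes N+N\otimes L+g_{S_r}^{-1}.
\end{equation}

Take first $f=-\hat x^0$, which equals $\ell$ on $\cC$. Then $Lf=\lambda\ell$, and $\lambda|Nf|\les\tau^2/\tau_p\les\ell$ by \eqref{three}. Since $df$ is timelike, \eqref{inverse} gives $|d_Sf|^2\le2\ell\lambda|Nf|\les\ell^2$. So $d\log\ell$ is regular. The derivatives of $\ell b=\eta(N,\,\cdot-p)$ are $O(\tau^2/\lambda+\tau^2)=O(\ell b)$, so $d\log b$ is regular as well. This proves the assertions on $\lambda,\vartheta,\Omega$ and on $L=\lambda(\,\cdot-p)$.

Finally, rotate the coordinates so that $\omega(q)=(0,0,1)$, and take $f=\hat x^j$ with $j=1,2$. At $q$ we have $f=Lf=0$. The relations $g^{-1}(df,df)=\tau^2$ and $g^{-1}(df,d\hat x^0)=0$ give $|d_Sf|=\tau$ and $\lambda\ell|Nf|\le\tau|d_S\ell|$. Thus \eqref{affine} is $O(\tau)$. So all derivatives of $\omega_j=\hat x^j/\ell$ at $q$ are $O(\Omega^{-1})$, and $\Omega\,\omega^*\zeta$ is regular.
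\end{proof}

The \emph{good components} $F_{\rm g}$ of $F$ on $\cC$ are $E_\nu$, $B_\nu$, and $F(L,e)=-(E+\nu\times B)\cdot e$ for $e$ tangent to $S_r$. A $2$-form is \emph{bad} if its good components vanish. The bad forms are spanned by the forms $L^\flat\wedge e^\flat$, where $\flat$ refers to $\eta$. Integrals over $\cC$ are taken with respect to $dS\,dr$.

\begin{lemma}[Flux and trace]\label{lem-flux}
Let $\ff(r)^2=\int_{S_r}(|F_{\rm g}|^2+|\Psi|^4)\,dS$ and $M=M(s_p)$. Then
\begin{gather*}
\int_0^{r_*}\ff^2dr\les T,\qquad\int_\cC(|\Psi|^2+\Gamma^2)\le T^C,\\
\int_\cC|F|^2\le T^CM,\qquad\int_0^{r_*}\!\!\int_{\Sp}|F|^2d\omega\,dr\le T^CM^{\frac53}.
\end{gather*}
The last two bounds also hold for $\tF$.
\end{lemma}
\begin{proof}
The cone is a graph over the variable $y$, and $dS\,dr=d\mathrm{vol}_{h_s}\le dy/\bra y$ on it. So the contributions of $\Psi$, $P$ and $\Gamma$ are controlled by Section \ref{sec-decay}.

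Let $\mathcal B_s\subset\Sigma_s$ be the region enclosed by $S_r$. It meets $O(T)$ dyadic shells, and for any function $u$
\[
\frac d{ds}\int_{\mathcal B_s}u=\int_{\mathcal B_s}(\partial_s+2\kappa)u-\int_{S_r}u .
\]
Take $u=|\tF|^2=|E-P|^2+|B|^2$, use Lemma \ref{lem-source}, and integrate the curl terms by parts. Since $k\le\kappa$ and $|E|^2+|B|^2-2\nu\cdot(E\times B)=|F_{\rm g}|^2$, we get
\[
\frac d{ds}\|\tF\|^2_{L^2(\mathcal B_s)}+\int_{S_r}|\tF_{\rm g}|^2\les\fe(s)\|\tF\|_{L^2(\mathcal B_s)} .
\]
This gives the first bound. Taking $u=|F|^2$, without integration by parts, gives
\[
\int_\cC|F|^2\les T+\int_{s_0}^{s_p}\!\!\int_{\mathcal B_s}|F|\big(|F|+|DF|+|\Psi|^2\big)\le T^CM
\]
by Corollary \ref{cor-low}. For the last bound, use $|F|\le M$ on $r\le M^{-1/3}$, and $d\omega\les M^{2/3}dS$ elsewhere.
\end{proof}

The next estimate is used at its critical exponent. What matters is that the constant in front of the first two terms does not depend on the connection. Localization to a scale on which the curvature is small is a standard device, cf.\ \cite{uhl}.

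\begin{lemma}\label{lem-hodge}
For a smooth $G$-connection on $\Sp$ with curvature $\fb\,d\omega$, and a smooth $\fg$-valued $1$-form $V$,
\[
\|V\|_{L^4}\les\|\dv_AV\|_{L^{4/3}}+\|\curl_AV\|_{L^{4/3}}+(1+\|\fb\|_{L^2})^{\frac12}\|V\|_{L^2}.
\]
\end{lemma}
\begin{proof}
Let $d=\epsilon(1+\|\fb\|_{L^2})^{-1}$ with $\epsilon$ small. Using two stereographic charts, cover $\Sp$ by squares $I$ of side $d$ whose doubles have bounded overlap. On $2I$ choose the gauge in which $A_1=0$, and $A_2=0$ on the left edge. Then $A_2$ is the integral of the curvature in $x_1$, so $\|A\|_{L^2(2I)}\les d\|\fb\|_{L^2}\le\epsilon$. The Hardy--Littlewood--Sobolev inequality, applied to a cutoff of $V$, gives
\[
\|V\|_{L^4(I)}\les\|\dv V\|_{L^{4/3}(2I)}+\|\curl V\|_{L^{4/3}(2I)}+d^{-\frac12}\|V\|_{L^2(2I)} .
\]
Passing to covariant derivatives costs $\|A\|_{L^2}\|V\|_{L^4}\les\epsilon\|V\|_{L^4(2I)}$. The resulting inequality is gauge invariant. Sum it in $\ell^4$ over the squares and absorb this last term.
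\end{proof}

Let $Z$ be a $\fg$-valued function on $\cC$ with $D_LZ=0$ and $Z|_{r=0}$ a fixed unit vector. Then $|Z|=1$. We orient spacetime so that $*F$ has electric part $-B$ and magnetic part $E$. Since $(*F)(L,e)=(B-\nu\times E)\cdot e$, the pullbacks to $\cC$ have the form
\[
F|_\cC=dr\wedge\fa+\fb\,d\omega,\qquad{*F}|_\cC=dr\wedge\star\fa+\fc\,d\omega .
\]
Here $\star$ is the Hodge operator of $\Sp$, $\fb=\Omega^2B_\nu$, $\fc=\Omega^2E_\nu$, and $|\fa|_{\Sp}\le\Omega|F_{\rm g}|$. The pullback of the Yang--Mills equation is
\begin{equation}\label{cone-ym}
D_r\fc-\dv_A\fa=\fj,\qquad|\fj|\les\Omega^2|\Psi|^2 .
\end{equation}
Let $D_\omega$ and $\Delta_\omega$ be the covariant gradient and Laplacian on the round sphere at fixed $r$. The error term of the parametrix in \cite{kr} is
\[
Y=\Delta_\omega Z-[\fc,Z].
\]
From $[D_r,D_a]=\fa_a$ and \eqref{cone-ym} we obtain
\begin{equation}\label{transport}
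D_rD_aZ=[\fa_a,Z],\qquad D_rY=2[\fa^a,D_aZ]-[\fj,Z],
\end{equation}
and both $D_\omega Z$ and $Y$ vanish at $r=0$. The same computation can be made in the coordinates $(\ell,\omega)$. Along a generator, $D_aZ$, $\fa\,dr$ and $\fj\,dr$ are unchanged by this reparametrization, because $D_LZ=0$ and $F(L,L)=0$. Hence \emph{both coordinate systems give the same function $Y$}.

\begin{lemma}\label{lem-Y}
For $r\le r_*$ we have $\|D_\omega Z\|_{L^2(\Sp)}+\|Y\|_{L^1(\Sp)}\le T^C$. If in addition $r\le T^{1/2}$, then
\[
\|Y\|_{L^{4/3}(\Sp)}\le r\exp(CT^{\frac34}).
\]
\end{lemma}
\begin{proof}
Let $\Theta(r)=\int_0^r\ff\les(rT)^{1/2}$. Since $\|\fa\|_{L^2(\Sp)}\le\ff$, equation \eqref{transport} gives $\|D_\omega Z\|_{L^2}\les\Theta$ and $\|Y\|_{L^1}\les\Theta^2+\int_\cC|\Psi|^2$. This proves the first claim.

By Lemma \ref{lem-cone}, $\Omega\le\Omega_*(r):=Cre^{Cr}$. So $\fb,\fc,\fj$ are $O(\Omega_*\ff)$ in $L^2(\Sp)$. The $1$-form $D_\omega Z$ has divergence $Y+[\fc,Z]$ and curl $[\fb,Z]$. With $w(r)=\|Y\|_{L^{4/3}}$, Lemma \ref{lem-hodge} yields
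\[
\|D_\omega Z\|_{L^4}\les w+\Omega_*\ff+(1+\Omega_*\ff)^{\frac12}\Theta\les w+\Omega_*\ff+\Theta+\Theta^2 .
\]
By \eqref{transport} and H\"older's inequality,
\[
w(r)\les\int_0^r\ff\,\big(w+\Omega_*\ff+\Theta+\Theta^2+\Omega_*\big)\,dr' .
\]
Gronwall's inequality gives $w\les e^{C\Theta}(\Omega_*T+\Theta^2+\Theta^3+\Omega_*\Theta)$. For $r\le T^{1/2}$ we have $\Theta\les T^{3/4}$ and $\Theta^2\les rT$, and the second claim follows.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{sec-main}
We first recall the local theory, cf.\ \cite{cbc,em}. In the gauge $A(N)=0$, equations \eqref{dirac}, \eqref{max} and $\partial_sA=E$ form a semilinear symmetric hyperbolic system. It propagates the constraints \eqref{gauss} and the relation between $A$ and $B$. On each unit ball of $\Sigma_s$, the radial gauge bounds $A$ in $C^3$ in terms of $\|F\|_{\cH^7}$. The usual energy method then applies with the $H^3$ norm of $(A,E,B)$ and the norm $\sum_{a+b\le3}\|\bra y^a\partial^b\Psi\|_{L^2}$. The weight is comparable to a constant on the ball, and it absorbs the derivatives of $\mu$, which are $O(\bra y)$. The local solutions patch together by uniqueness.

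We obtain a smooth solution, with $F$, $DF$, $\Psi$ bounded, on an interval whose length depends only on $\|F\|_{\cH^7}+\|\Psi\|_{\cX^7}$. This norm stays bounded on that interval (see the end of Section \ref{sec-energy}). So the solution continues as long as the norm does not blow up. By the equations, the norms of order six are locally Lipschitz in $s$, and hence $\fe$ is continuous.

The continuity argument rests on the next two propositions.

\begin{prop}[$L^\infty$-estimate]\label{prop-infty}
Under \eqref{apriori}, $M(s_1)\le\exp(CT^{3/4})$.
\end{prop}

\begin{prop}[Weighted energy estimate]\label{prop-energy}
Under \eqref{apriori},
\begin{equation}\label{high}
\|F(s_1)\|_{\cH^7}+\|\Psi(s_1)\|_{\cX^7}\le\exp(CT^{\frac34}).
\end{equation}
\end{prop}

Integration by parts and the Cauchy--Schwarz inequality give $\|\Psi\|_{\cX^n}^2\les\|\Psi\|_{\cX^{n-1}}\|\Psi\|_{\cX^{n+1}}$. By conservation of charge, it follows that $\|\Psi\|_{\cX^6}\les Q^{1/14}\|\Psi\|_{\cX^7}^{6/7}$. Also $e^{-s_0}Q^{1/14}\le\ve^{1/14}$ by \eqref{data}. In particular $\fe(s_0)\le\frac12$ for small $\ve$. If \eqref{apriori} holds on $[s_0,s_1]$, then \eqref{high} gives
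\[
\fe(s_1)\le\ve^{\frac1{14}}e^{-(s_1-s_0)}\exp\big(C(2+s_1-s_0)^{\frac34}\big)\le\tfrac12e^{-\frac12(s_1-s_0)},
\]
provided $\ve$ is small in terms of $K$. Therefore the solution exists for all $s\ge s_0$, and \eqref{apriori} and \eqref{high} hold for every $s_1$.

It remains to translate these bounds. We have $|\Lambda|^2\les\bra y$ and $\bra{t+|x|}\les\tau\bra y$. So \eqref{dec1} follows from $|\Psi|\les\bra y^{-2}$. With $u,v=t\mp|x|$, the null vectors $N\mp\partial_\chi$ equal $2\bra u\partial_u$ and $2\bra v\partial_v$. Hence the Cartesian components of $F$ are $O(\tau^{-1}\bra u^{-1}|F|)$. Since $t\ge\sinh s$, the right side of \eqref{high} at time $s$ is $O_\delta(\bra t^\delta)$. This gives \eqref{dec2}. It also gives \eqref{dec3} for $\chi\le1$, where $\tau\sim\bra v$. For $\chi\ge1$ we use the trace inequality $R\|F\|_{L^2(d\theta)}\les\|F\|_{\cH^1}$ and $R\tau=|x|\sim\bra v$. This proves $(i)$. Part $(ii)$ is proved in Section \ref{sec-asym}.

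\section{Proof of Propositions \ref{prop-infty} and \ref{prop-energy}}\label{sec-energy}

\subsection{Idea of proof}
We represent $\tF(p)$ by an integral over $\cC$. A Cartesian component of $\tF$ is not a good unknown, because a constant bivector becomes very large in the frame $e_\mu$ far from $p$. We keep only the part of it which pairs with bad forms, and this part has size $\vartheta$. The cost is a transversal derivative of the good components, which the field equations turn into tangential derivatives.

By Lemma \ref{lem-flux}, the resulting terms are sublinear in $M$, except possibly the one containing $Y$. By Lemma \ref{lem-Y}, that term is sublinear as well for $r\le T^{1/2}$. The rest of it only involves $M(s_p-T^{1/2})$.

\subsection{The $L^\infty$-estimate}
We use the notation of Section \ref{sec-null}.

\smallskip
\textbf{Representation formula.} Let $f$ be a smooth $\fg$-valued function near $\cC$ which vanishes near $\Sigma_{s_0}$. Let $(\hat t,\hat r,\omega)$ be the polar form of the coordinates $\hat x$. On $\cC$ we have $\hat r=\ell$, $D_\ell=D_{\hat r}-D_{\hat t}$, and
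\[
D_\ell(D_{\hat r}+D_{\hat t})(\hat rf)=\ell\,\square f-\ell^{-1}\Delta_\omega f-\ell\,[F_{\hat t\hat r},f],
\]
with $\Delta_\omega$ taken at fixed $\ell$. Pair this with $Z$ and integrate in $(\ell,\omega)$. In these coordinates $\fc=\ell^2F_{\hat t\hat r}$, so the last two terms produce $-\ell^{-1}\bra{Y,f}$. Changing variables by $d\ell=\lambda\ell\,dr$, we obtain the formula of \cite{em,kr}:
\begin{equation}\label{kirch}
4\pi\bra{Z,f}(p)=\int_0^{r_*}\!\!\int_{\Sp}\Big(\bra{Y,f}-\Omega^2\bra{Z,\tau^2\square f}\Big)\lambda\,d\omega\,dr .
\end{equation}

For general $f$, apply \eqref{kirch} to $\xi(s)f$ and let $\xi$ tend monotonically to the indicator function of $\{s>s_0\}$, with $\xi'\ge0$. We have
\[
\tau^2\square(\xi f)=\xi\tau^2\square f-2\xi'D_sf-\xi''f+c\,\xi'f .
\]
Integrate the term with $\xi''$ by parts in $r$, and use Lemma \ref{lem-cone}$(i)$. We find that \eqref{kirch} holds up to an error bounded by a multiple of
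\begin{equation}\label{bdry}
\int_{S_{r_*}}\big(|\bD f|+(1+\lambda)|f|\big)\lambda\,dS .
\end{equation}

\smallskip
\textbf{Choice of $f$.} Let $\Xi=\partial_{\hat x^\mu}\wedge\partial_{\hat x^\nu}$. We pair bivectors with $2$-forms by $(X\wedge X')\cdot F=F(X,X')$. There is a smooth $1$-form $\zeta$ on $\Sp$, depending only on $\mu,\nu$, such that
\[
\Xi\cdot(L^\flat\wedge e^\flat)=\lambda\ell^2(\omega^*\zeta)(e),\qquad e\in TS_r .
\]
Let $V$ be the vector field tangent to $S_r$ with $g(V,e)=\vartheta\Omega\,(\omega^*\zeta)(e)$. Then $(N\wedge V)\cdot(L^\flat\wedge e^\flat)=\tau^4g(V,e)$. Since $\tau^4\vartheta\Omega=\tau_p^2\lambda\ell^2$, the bivectors $N\wedge V$ and $\tau_p^2\Xi$ agree on bad forms.

Extend $V$ off $\cC$ by making its components independent of $s$. Take a smooth function $\varphi(r)$ equal to $1$ for $r\le1$ and to $0$ for $r\ge2$, and set
\[
\sB=\varphi(r)\,\tau_p^2\Xi+(1-\varphi(r))\,N\wedge V,\qquad f=\sB\cdot\tF .
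\]
Then $f(p)=\tF(e_\mu,e_\nu)(p)$, and $\nabla\sB=0$ for $r\le1$. By Lemma \ref{lem-cone},
\begin{equation}\label{B}
|\sB|+|\nabla\sB|+|\nabla^2\sB|\les\vartheta\quad\text{on }\cC .
\end{equation}
The space of bad forms is $\nabla$-parallel along each generator, and $\sB-\tau_p^2\Xi$ annihilates it. Hence $\nabla_L\sB$ annihilates it too. In other words,
\begin{equation}\label{LB}
\nabla_L\sB\in{\textstyle\bigwedge^2}T\cC\oplus\R\,(L\wedge N).
\end{equation}

\smallskip
\textbf{Expansion of $\square f$.} We have
\begin{equation}\label{boxf}
\tau^2\square f=\sB\cdot\tau^2\square\tF+(\tau^2\square\sB)\cdot\tF+2g^{\mu\nu}\nabla_\mu\sB\cdot\bD_\nu\tF .
\end{equation}
The second term is $O(\vartheta|\tF|)$. For the first, commuting derivatives in the divergence of $d_A\tF$ gives
\[
\tau^2\square\tF_{\mu\nu}=g^{\sigma\sigma'}\big([F_{\sigma\mu},\tF_{\sigma'\nu}]-[F_{\sigma\nu},\tF_{\sigma'\mu}]\big)+O(|\fJ|+|\bD\fJ|).
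\]
The bilinear expression vanishes when both arguments are bad, since each contraction is then a multiple of $L_\mu L_\nu$. By Lemma \ref{lem-source},
\[
|\sB\cdot\tau^2\square\tF|\les\vartheta\big(|F_{\rm g}||F|+\Gamma\big).
\]

By \eqref{inverse}, the only transversal derivative of $\tF$ in the third term of \eqref{boxf} is $2\nabla_L\sB\cdot\bD_N\tF$. For $X,X'$ tangent to $\cC$,
\[
(\bD_N\tF)(X,X')=(d_A\tF)(N,X,X')-(\bD_X\tF)(X',N)-(\bD_{X'}\tF)(N,X).
\]
The component $(\bD_N\tF)(L,N)$ equals $\pm(\bD_N{*\tF})(X,X')$ for an orthonormal basis $X,X'$ of $TS_r$, so the same identity applies to it. By \eqref{B} and \eqref{LB}, the third term therefore has the form
\[
\mathsf C^i\cdot\bD_i\tF+O(\vartheta\Gamma).
\]
Here $i$ runs over directions tangent to $\cC$, the tensor $\mathsf C$ vanishes for $r\le1$, and $\mathsf C$ and its first tangential derivatives are $O(\vartheta)$.

We insert this into \eqref{kirch} and integrate $\bD_i$ by parts on $\cC$. The density $\lambda\,dS\,dr$ has bounded logarithmic derivatives for $r\ge1$, the tangential derivative of $Z$ has size $\Omega^{-1}|D_\omega Z|$, and $\lambda\vartheta\le\Omega^{-1}$. Taking the supremum over $\mu,\nu$ and $Z(p)$, we arrive at $|\tF(p)|\les\sum_{i=0}^4\mathcal I_i$, where
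\begin{gather*}
\mathcal I_0=\int_{S_{r_*}}\Omega^{-1}\big(|\bD\tF|+(1+\lambda)|\tF|\big)\,dS,\qquad
\mathcal I_1=\int_\cC\Omega^{-1}\big(\Gamma+|\tF|\big),\\
\mathcal I_2=\int_{\cC\cap\{r\ge1\}}\Omega^{-2}|D_\omega Z||\tF|,\qquad
\mathcal I_3=\int_\cC\Omega^{-1}|F_{\rm g}||F|,\\
\mathcal I_4=\int_0^{r_*}\!\!\int_{\Sp}\Omega^{-1}|Y||\tF|\,d\omega\,dr .
\end{gather*}
The term $\mathcal I_0$ accounts for \eqref{bdry} and for the boundary term of the last integration by parts. Below $M=M(s_p)$.

\smallskip
\textbf{Estimate for $\mathcal I_0$.} On $\Sigma_{s_0}$, Lemma \ref{lem-source} gives
$|\tF|+|\bD\tF|\les|F|+|DF|+\bra y^{-3}$.
If $r_*\le1$, then $\mathcal I_0\les1$ by Lemma \ref{lem-cone}$(ii)$. If $r_*\ge1$, we use $\lambda\les1$, $\|\Omega^{-1}\|^2_{L^2(S_r)}=4\pi$ and the Cauchy--Schwarz inequality. Cover $S_{r_*}$ by balls of fixed small radius with bounded overlap. By Lemma \ref{lem-cone}$(iii)$ it has bounded area in each ball, and the balls meet $O(T)$ dyadic shells. The Sobolev embedding on each ball gives
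\[
\mathcal I_0\les T^{\frac12}\big(1+\|F(s_0)\|_{\cH^3}\big)\les T^{\frac12}.
\]

\smallskip
\textbf{Estimates for $\mathcal I_1$, $\mathcal I_2$ and $\mathcal I_3$.} Recall that $\Omega^{-2}dS=d\omega$, and that $\Omega\gtrsim1$ for $r\ge1$. The Cauchy--Schwarz inequality and Lemmas \ref{lem-flux} and \ref{lem-Y} give
\begin{gather*}
\mathcal I_1+\mathcal I_2\le T^C\big(\|\Gamma\|_{L^2(\cC)}+\|\tF\|_{L^2(\cC)}\big)\le T^CM^{\frac12},\\
\mathcal I_3\le\|\ff\|_{L^2}\Big(\iint|F|^2d\omega\,dr\Big)^{\frac12}\le T^CM^{\frac56}.
\end{gather*}

\smallskip
\textbf{Estimate for $\mathcal I_4$.} On $r\ge T^{1/2}$ we use the $L^1$ bound for $Y$. This part is at most $T^CM(s_p-T^{1/2})$. On $r\le T^{1/2}$ we use the $L^{4/3}$ bound, together with $r\Omega^{-1}\les1+r$ and $\|\tF\|_{L^4(\Sp)}^2\les M\|\tF\|_{L^2(\Sp)}$. This part is at most
\[
\exp(CT^{\frac34})M^{\frac12}\Big(\iint|\tF|^2d\omega\,dr\Big)^{\frac14}\le\exp(CT^{\frac34})M^{\frac{11}{12}} .
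\]

\smallskip
\textbf{Conclusion.} The function $M(s)$ is finite and nondecreasing, and $|F-\tF|\les1$. So for every $s\in[s_0,s_1]$,
\[
M(s)\le T^CM(s-T^{\frac12})+\exp(CT^{\frac34})M(s)^{\frac{11}{12}} .
\]
By Young's inequality, $M(s)\le T^CM(s-T^{1/2})+\exp(CT^{3/4})$ with a larger $C$. After at most $T^{1/2}+1$ iterations the argument of $M$ falls below $s_0$. Hence
\[
M(s_1)\le\exp\big(CT^{\frac12}\log T+CT^{\frac34}\big),
\]
which proves Proposition \ref{prop-infty}. \qed

\subsection{The weighted energy estimate}
The commutator of $D$ with the mass term has size $\bra y$, and so does the commutator of $\bra y$ with $\cD$. Estimating them separately would give exponential growth. The following operator arranges them into a skew-Hermitian matrix. Let $w=\tau^{-1}D\bra y$. This vector field is regular, and
\[
D\mu=m\bra yw,\qquad mD\bra y=\mu w .
\]
We define $\DD=(\DD_1,\dots,\DD_4)$ by
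\[
\DD_j=D_j\quad(j\le3),\qquad\DD_4=im\bra y-\tfrac12\beta\,\al\cdot w .
\]
By induction on $n$, $\sum_{j\le n}|\DD^j\Psi|\sim\sum_{a+b\le n}\bra y^a|D^b\Psi|$ pointwise.

\begin{lemma}\label{lem-DD}
There are regular matrices $\sM_n$ with $\sM_n+\sM_n^*\ge0$ such that
\begin{equation}\label{comm-psi}
(\cL+\sM_n)\DD^n\Psi=\sum_{b<n}c\,\DD^b\Psi+\sum_{a+b<n}c\,(D^aF)\,\DD^b\Psi .
\end{equation}
\end{lemma}
\begin{proof}
The Clifford relations give
\begin{gather*}
[\cL,im\bra y]=i\mu\,\al\cdot w,\qquad[i\mu\beta,-\tfrac12\beta\,\al\cdot w]=-i\mu\,\al\cdot w,\\
[D_s+\cD,-\tfrac12\beta\,\al\cdot w]=\beta w^jD_j+c .
\end{gather*}
The two large terms cancel. Also $[i\mu\beta,D_j]=-im\bra yw_j\beta=-\beta w_j\DD_4+c$. Together with \eqref{comm}, this gives, on tensor-valued spinors,
\[
[\cL,\DD_j]=-k_{jl}\DD_l-\beta w_j\DD_4+c+cF,\qquad[\cL,\DD_4]=\beta w^j\DD_j+c .
\]
Thus $[\cL,\DD]=-\sM_1\DD+c+cF$, where
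\[
\sM_1=\begin{pmatrix}k&\beta w\\-\beta w^{\mathsf T}&0\end{pmatrix},\qquad\sM_1+\sM_1^*=\begin{pmatrix}2k&0\\0&0\end{pmatrix}\ge0 .
\]
The commutator of $\DD$ with a regular coefficient is regular, and $[\DD,D^aF]$ is multiplication by $D^{a+1}F$. So \eqref{comm-psi} follows by induction, with $\sM_n$ the sum of $n$ copies of $\sM_1$, one acting on each index.
\end{proof}

Call a quantity \emph{acceptable} if it is at most $\exp(CT^{3/4})$ on $[s_0,s_1]$. Sums and products of acceptable quantities are acceptable. We know that $\|F\|_{\cH^0}$, $\|\Psi\|_{\cX^0}$, $\|F\|_{L^\infty}$ and $\|\bra y^2\Psi\|_{L^\infty}$ are acceptable. Let $1\le n\le7$, and suppose that $\|F\|_{\cH^{n-1}}$ and $\|\Psi\|_{\cX^{n-1}}$ are acceptable.

Consider a product in \eqref{comm-psi}, so that $a+b\le n-1$. Then
\[
\|D^aF\,\DD^b\Psi\|_{L^2}\les
\begin{cases}
\|F\|_{L^\infty}\|\Psi\|_{\cX^{n-1}}&\text{if }a=0,\\
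\|F\|_{\cH^{n-1}}\|\bra y^2\Psi\|_{L^\infty}&\text{if }b=0,\\
\|F\|_{\cH^{n-1}}\|\Psi\|_{\cX^{n-1}}&\text{if }a,b\ge1 .
\end{cases}
\]
In the last case $a,b\le n-2$, and we used $H^1\subset L^4$ on each shell. By Lemma \ref{lem-energy} with $\sM=i\mu\beta+\sM_n$, the norm $\|\Psi\|_{\cX^n}$ is acceptable.

The source \eqref{comm-F} is treated in the same way. An undifferentiated factor goes in $L^\infty$, and otherwise both factors go in $L^4$. Its $\cH^0$ norm is then bounded by a multiple of
\[
\big(\|\Psi\|_{L^\infty}+\|\Psi\|_{\cX^n}\big)\|\Psi\|_{\cX^n}+\big(1+\|F\|_{L^\infty}+\|F\|_{\cH^{n-1}}\big)\|F\|_{\cH^{n-1}} .
\]
By Lemma \ref{lem-energy}, $\|F\|_{\cH^n}$ is acceptable. This closes the induction and proves Proposition \ref{prop-energy}. \qed

\smallskip
The same induction, without \eqref{apriori}, shows that the norms of order seven stay bounded on any compact interval on which $F$, $DF$ and $\Psi$ are bounded. Only the case $b=0$ changes. There we use $\|DF\|_{L^\infty}\|\Psi\|_{L^2}$ if $a=1$, and $\|F\|_{\cH^{n-1}}\|\Psi\|_{\cX^2}$ if $a\ge2$. This is the fact used in the local theory of Section \ref{sec-main}.

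\section{Modified asymptotic states}\label{sec-asym}
We now prove part $(ii)$ of Theorem \ref{mainthm}. The gauge transformation $\psi\mapsto\cW^{-1}\psi$ leads to the gauge $A(N)=0$. So we may assume that $\cW=1$ and $D_s=\partial_s$.

\smallskip
\textbf{The limiting profile.} For $y$ in a compact set, $\mu=\frac12me^s+O(e^{-s})$ and $\kappa=O(e^{-2s})$. By \eqref{ode}, \eqref{rem} and \eqref{apriori},
\[
\partial_s\big(e^{\frac i2me^s\beta}\Phi\big)=O\big(e^{-\frac12(s-s_0)}\big).
\]
Hence $e^{\frac i2me^s\beta}\Psi$ converges locally uniformly to a continuous function $a(y)$. Since $|\Psi|\les\bra y^{-2}$, dominated convergence and \eqref{vol} show that no charge is lost:
\begin{equation}\label{norm}
\int|a|^2\frac{dy}{\bra y}=Q .
\end{equation}

Let $\Lambda_\infty(y)=\lim_{s\to\infty}\Lambda(s,y)$ and $\varrho=(t^2-|x|^2)^{1/2}$. Define
\[
\psi_a(t,x)=\varrho^{-\frac32}\Lambda_\infty(x/\varrho)\,e^{-im\varrho\beta}\,a(x/\varrho)\quad\text{for }|x|<t,
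\]
and $\psi_a=0$ elsewhere. Fix $0<\sigma<1$. In the region $|x|\le\sigma t$ the variable $y$ is bounded. There $\varrho=\frac12e^s+O(e^{-s})$, $\tau/\varrho\to1$ and $x/\varrho-y\to0$ as $t\to\infty$. So $t^{3/2}(\psi-\psi_a)\to0$ uniformly in that region, and in particular
\begin{equation}\label{inner}
\|\psi(t)-\psi_a(t)\|_{L^2(|x|\le\sigma t)}\to0 .
\end{equation}

\smallskip
\textbf{Proof of \eqref{scatt}.} We use the classical asymptotics of the free Dirac flow. For each $a\in L^2(dy/\bra y)$ there is $\phi\in L^2(\R^3)$, of the same norm, such that
\begin{equation}\label{free}
\|U(t)\phi-\psi_a(t)\|_{L^2}\to0 .
\end{equation}
Indeed, let $a_\pm=\frac12(1\pm\beta)a$. Then $\Lambda_\infty(y)a_\pm(y)$ is an eigenvector of $\al\cdot\xi+m\beta$ at $\xi=\pm my$, with eigenvalue $\pm m\bra y$. For $a\in C_0^\infty$, stationary phase gives \eqref{free} with $\phi=\phi_++\phi_-$ and
\[
\widehat{\phi_\pm}(\pm my)=C_\pm\bra y^{-1}\Lambda_\infty(y)a_\pm(y)
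\]
for suitable constants $C_\pm$. The general case follows by density, because the substitution $y=x/\varrho$ gives
\begin{equation}\label{tail}
\|\psi_a(t)\|^2_{L^2(|x|\ge\sigma t)}\le2\int_{|y|\ge\sigma\bra y}|a|^2\frac{dy}{\bra y},\qquad0\le\sigma<1 .
\end{equation}

By \eqref{norm}, \eqref{free} and \eqref{tail}, the mass of $\psi_a(t)$ in $|x|\le\sigma t$ is as close to $Q$ as we like when $\sigma$ is close to $1$ and $t$ is large. By \eqref{inner} the same is true of $\psi(t)$. On the other hand, the Dirac current is conserved and causal, so $\|\psi(t)\|_{L^2}^2\le Q$. Therefore
\[
\lim_{\sigma\to1}\limsup_{t\to\infty}\|\psi(t)\|_{L^2(|x|\ge\sigma t)}=0 .
\]
Combining this with \eqref{inner}, \eqref{free} and \eqref{tail}, we obtain \eqref{scatt}. The proof of Theorem \ref{mainthm} is complete. \qed

\begin{thebibliography}{99}

\bibitem{bor} V.~Borges. Modified scattering and asymptotic completeness for a massive Dirac--wave system in dimension three. arXiv:2611.18854.

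\bibitem{ckly} Y.~Cho, S.~Kwon, K.~Lee, and C.~Yang. The modified scattering for Dirac equations of scattering-critical nonlinearity. arXiv preprint, August 2022.

\bibitem{cl} Y.~Cho and K.~Lee. The global dynamics for the Maxwell--Dirac system. arXiv:2406.18887.

\bibitem{cl2} Y.~Cho and K.~Lee. The retarded interaction and non-scattering for 3D Maxwell--Dirac system. arXiv:2611.17595.

\bibitem{cbc} Y.~Choquet-Bruhat and D.~Christodoulou. Existence of global solutions of the Yang--Mills, Higgs and spinor field equations in $3+1$ dimensions. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 14:481--506, 1981.

\bibitem{cs} A.~Comech and D.~Stuart. Small amplitude solitary waves in the Dirac--Maxwell system. \emph{Commun. Pure Appl. Anal.}, 17:1349--1370, 2018.

\bibitem{em} D.~M. Eardley and V.~Moncrief. The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space, I and II. \emph{Comm. Math. Phys.}, 83:171--191 and 193--212, 1982.

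\bibitem{egs} M.~J. Esteban, V.~Georgiev, and E.~S\'er\'e. Stationary solutions of the Maxwell--Dirac and the Klein--Gordon--Dirac equations. \emph{Calc. Var. Partial Differential Equations}, 4:265--281, 1996.

\bibitem{fwy} A.~Fang, Q.~Wang, and S.~Yang. Global solution for massive Maxwell--Klein--Gordon equations with large Maxwell field. arXiv:1902.08927.

\bibitem{fst} M.~Flato, J.~C.~H. Simon, and E.~Taflin. Asymptotic completeness, global existence and the infrared problem for the Maxwell--Dirac equations. \emph{Mem. Amer. Math. Soc.}, 127(606), 1997.

\bibitem{fw} L.~L. Foldy and S.~A. Wouthuysen. On the Dirac theory of spin 1/2 particles and its non-relativistic limit. \emph{Phys. Rev.}, 78:29--36, 1950.

\bibitem{geo} V.~Georgiev. Small amplitude solutions of the Maxwell--Dirac equations. \emph{Indiana Univ. Math. J.}, 40:845--883, 1991.

\bibitem{his} S.~Herr, M.~Ifrim, and M.~Spitz. Modified scattering for the three dimensional Maxwell--Dirac system. \emph{Ann. PDE}, 12, article 14, 2026.

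\bibitem{kl} S.~Klainerman. Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions. \emph{Comm. Pure Appl. Math.}, 38:631--641, 1985.

\bibitem{kr} S.~Klainerman and I.~Rodnianski. A Kirchoff--Sobolev parametrix for the wave equation and applications. \emph{J. Hyperbolic Differ. Equ.}, 4:401--433, 2007.

\bibitem{lm} P.~G. LeFloch and Y.~Ma. Nonlinear stability of self-gravitating massive fields. \emph{Ann. PDE}, 10, 2024.

\bibitem{psa} M.~Psarelli. Maxwell--Dirac equations in four-dimensional Minkowski space. \emph{Comm. Partial Differential Equations}, 30:97--119, 2005.

\bibitem{pusa} F.~Pusateri. Modified scattering for the boson star equation. \emph{Comm. Math. Phys.}, 332:1203--1234, 2014.

\bibitem{tau} G.~Taujanskas. Large data decay of Yang--Mills--Higgs fields on Minkowski and de Sitter spacetimes. arXiv:1902.08519.

\bibitem{uhl} K.~Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.}, 83:31--42, 1982.

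\bibitem{wyy} D.~Wei, S.~Yang, and P.~Yu. On the global dynamics of Yang--Mills--Higgs equations. arXiv:2203.12143.

\end{thebibliography}
\end{document}
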